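\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{\indent Definition}
\newtheorem{Rem}[Thm]{\indent Remark}
\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}
\newenvironment{Proofof}[1]{{\it Proof of #1.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fn}{\mathfrak{n}}
\DeclareMathOperator{\FL}{FL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
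\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Lattices and their loops: filling length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that lattices in connected Lie groups, and $S$-arithmetic subgroups of
reductive groups over number fields, have linear filling length. This includes
$\SL_3(\BZ)$ and the other irreducible non-uniform lattices of rank two, whose
Dehn functions are exponential.
\end{abstract}

\noindent {\footnotesize Math.\ Subj.\ Class.\ (2020) numbers:
20F65 (11F06, 20F69, 22E40).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $\Gamma$ be a finitely presented group. A word representing the neutral
element can be transformed into the empty word by means of the relators. The
\emph{Dehn function} measures how many relators are needed. The \emph{filling
length function}, due to Gromov \cite[5.C]{Gr}, measures how long the
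intermediate words have to be. In geometric terms, it tells how far a loop must
be stretched in order to be contracted to its base point. It bounds the
\emph{isodiametric function}, and its exponential bounds the Dehn function
\cite{GR}. \\

Two conditions are known to force the filling length to be linear:
(A)~the existence of an \emph{asynchronous combing} \cite{Ge},
(B)~simple connectedness of all \emph{asymptotic cones} \cite{Gr,Ri}, which
holds when the Dehn function is quadratic \cite{Pa}. \\

The estimation of the filling invariants of lattices is one of the themes of
\cite[Chap.~5]{Gr}. Condition~(A) covers uniform lattices in semi-simple
groups, and semi-direct products of $\BZ^d$ with free groups \cite{Br}.
Condition~(B) covers nilpotent groups and lattices of rank one. It also covers
irreducible lattices of rank at least three, by the work of Young \cite{Y} and
Leuzinger--Young \cite{LY}, which a recent preprint of K\"ohl \cite{K} extends
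to $S$-arithmetic groups. But for irreducible non-uniform lattices of rank two,
the Dehn function is exponential \cite{E,LP}, and no asymptotic cone is simply
connected \cite[Cor.~D]{K}. As far as we can tell, the expectation that the
filling length of $\SL_3(\BZ)$ is nonetheless linear goes back to Gromov. We
know of no proof in the literature. Note that even from simultaneous bounds,
exponential for the area and linear for the diameter, the general estimate of
\cite{GR} would only produce a quadratic bound. \\

Our main result (Theorem~\ref{6B}) is the following.

\medskip
\emph{Every lattice in a connected Lie group has linear filling length. So has
every $S$-arithmetic subgroup of a reductive group over a number field.}
\medskip

In order to prove it, we
(1)~show that linear filling length is preserved by extensions with polycyclic
kernel,
(2)~introduce \emph{registers}, that is, short words for the elements of a
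subgroup, which can be multiplied without becoming long,
(3)~explain how to glue registers along a space of non-positive curvature,
(4)~reduce the construction of registers on arithmetic groups to the case of
cyclic unipotent groups,
(5)~treat that case,
(6)~assemble the pieces. Step~($i$) is the subject of Section~$i$. \\

Several of our tools have antecedents. Words of logarithmic length for
unipotent elements are due to Lubotzky, Mozes and Raghunathan \cite{LMR}, whose
main theorem we use. The idea of subdividing the symmetric space at a scale
proportional to the depth in the cusp, and of thus reducing to relations between
such words in parabolic subgroups, is Young's \cite{Y} (see also \cite{BEW}).
Bridson and Riley \cite{BR} pass from a short word for $a^k$ to one for
$a^{k+1}$ in logarithmic space, in a Baumslag--Solitar group. The parity
argument of Lemma~\ref{1F} is the usual proof of the mountain climbing theorem
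\cite{GPY}. As for the methods, what we believe to be new is the extension
theorem, and the uniqueness of registers (Proposition~\ref{2C}). The latter
replaces all explicit computations with relations between unipotent elements.
It is the reason why no case distinction according to root systems occurs. \\

The contents of the sections are as follows. \\

Section~\ref{1} deals with an extension of a group $Q$ by $\BZ^d$, which need be
neither split nor central. A contraction of a loop in $Q$ lifts up to an error,
which describes a closed path in $\BZ^d$. We remove the coordinates of this
error one after the other, by running two copies of the contraction against
each other (Theorem~\ref{1C}). \\

In Section~\ref{2}, we define registers. The subgroups of interest are in
general exponentially distorted, so that their registers have to use words
leaving the subgroup. Under a mild connectivity hypothesis, any two registers
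are equivalent. It follows that registers pass to commensurable subgroups and
to semi-direct products. \\

Section~\ref{3} contains two gluing results. Theorem~\ref{3A} is designed for
symmetric spaces, and Theorem~\ref{3B} for buildings. Section~\ref{4} deduces
the hypotheses of the former from reduction theory. An induction over all
algebraic subgroups then yields Theorem~\ref{4B}: a register on an arithmetic
group exists as soon as there are registers for its root elements. \\

These are constructed in Section~\ref{5}, where the rank is assumed to be at
least two. At archimedean places, they come from Theorem~\ref{1C}, applied to a
nilpotent-by-free group. In the presence of a finite place, they are given by a
radix expansion. Section~\ref{6} concludes. \\

{\bf Conventions}: For a word $w$, we denote by $|w|$ its length, and by
$\bar w$ its value in the group. It is \emph{null} if $\bar w = 1$. For a group
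element $g$, the symbol $[g]$ stands for a fixed shortest word of value $g$, and
\[
\ell(g) := 1 + \bigl| [g] \bigr| \; .
\]
Even if $g$ is taken from a subgroup, $[g]$ and $\ell(g)$ refer to the ambient
finitely presented group. The constants implicit in $O(\,\cdot\,)$ and $\asymp$
depend on the groups and on the fixed auxiliary data, but never on the variable
words, elements or points.

\section{Polycyclic extensions}
\label{1}

After fixing the rules for computing with words, we prove in this section that
an extension by $\BZ^d$ increases the filling length by a bounded factor at most
(Theorem~\ref{1C}). \\

Fix a finite presentation of a group $\Gamma$. An \emph{elementary move} on a
word is a free reduction, a free expansion, or the replacement of a subword $u$
by $v$, where $uv^{-1}$ is a cyclic conjugate of a relator or of its inverse.

\begin{Def} \label{1A}
(a)~We write $w \sim w'$ \emph{in space $n$} if $w$ and $w'$ are joined by a
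sequence of elementary moves, all of whose words have length at most $n$.
\\[0.1cm]
(b)~$\FL_\Gamma(n)$ is the least $N$ such that $w \sim \emptyset$ in space $N$,
for all null words $w$ with $|w| \le n$. The group has \emph{linear filling
length} if $\FL_\Gamma(n) = O(n)$.
\end{Def}

This agrees with the definition by van Kampen diagrams \cite[Sect.~2]{BR}.
Linear filling length is a quasi-isometry invariant \cite[Thm.~D]{BR}. It is
therefore insensitive to the presentation, to subgroups of finite index, and to
finite kernels.

\begin{Rem} \label{1B}
The following rules will be used without mention. \\[0.1cm]
(a)~A chain of equivalences in space $n$ is an equivalence in space $n$,
\emph{however long the chain is}. \\[0.1cm]
(b)~If $w \sim w'$ in space $n$, then $w^{-1} \sim w'^{-1}$ in space $n$, and
$uwv \sim uw'v$ in space $n + |u| + |v|$. We have $ww^{-1} \sim \emptyset$ in
space $2|w|$. \\[0.1cm]
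(c)~Two words of bounded length and of the same value are equivalent in bounded
space. Substituting one for the other inside a word will be called a
\emph{bounded move}. \\[0.1cm]
(d)~If $\Gamma$ has linear filling length and $\bar w = \bar w'$, then
$w \sim ww'^{-1}w' \sim w'$ in space $O(|w| + |w'|)$. \\[0.1cm]
Since (b) costs space, it must only be nested a bounded number of times. All our
arguments involving an unbounded number of steps are therefore arranged as
chains in the sense of (a).
\end{Rem}

\begin{Thm} \label{1C}
Let $1 \to \BZ^d \to E \to Q \to 1$ be an exact sequence, with $Q$ finitely
presented. Then for a suitable finite presentation of $E$, we have
$\FL_E(n) = O(\FL_Q(n) + n)$.
\end{Thm}

The proof needs three lemmata. Choose a finite presentation of $E$, whose
generators are a basis $e_1,\ldots,e_d$ of $\BZ^d$, together with one lift of
each generator of $Q$. Call the $e_j^{\pm 1}$ \emph{basic letters}. For
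$0 \le i \le d$, define the relation $\approx_i$ in the same way as $\sim$, but
with one additional move: the insertion or deletion, \emph{at the left end} of
the word, of a letter $e_j^{\pm 1}$ with $j \le i$. Thus, $\approx_0$ equals
$\sim$.

\begin{Lem} \label{1D}
For words $u$, $v$ and a basic letter $b$, we have $ubv \approx_d uv$ in space
$O(|u| + |v| + 1)$.
\end{Lem}

\begin{Proof}
Write $u = a_1 \cdots a_m$, and denote by $\varphi_j$ the automorphism of
$\BZ^d$ given by conjugation by the letter $a_j$. For
$y = (y_0,\ldots,y_m) \in (\BZ^d)^{m+1}$, put
\[
U(y) := [z_1] a_1 [z_2] a_2 \cdots [z_m] a_m [y_m] \; , \quad \text{where}
\quad z_j := y_{j-1} - \varphi_j(y_j) \; .
\]
The value of this word is $y_0 \bar u$. Define $y^*$ by $y^*_m := b$ and
$y^*_{j-1} := \varphi_j(y^*_j)$. Then $U(0) = u$ and $U(y^*) = u[b]$.

Consider those $y$ which lie at distance at most $1$, in the maximum norm, from
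the real segment joining $0$ to $y^*$. For these, the $z_j$ and $y_m$ are
bounded, whence $|U(y)| = O(m+1)$. One can pass from $0$ to $y^*$ through such
points, changing one coordinate by $\pm 1$ at each step: round the coordinates
of a point moving along the segment. A change of $y_j$ with $j \ge 1$ is a
bounded move on the subword $[z_j] a_j [z_{j+1}]$, resp.\ $[z_m] a_m [y_m]$.
A change of $y_0$ is the insertion of a basic letter at the left end, followed
by a bounded move.
\end{Proof}

\begin{Lem} \label{1E}
If $w \approx_d \emptyset$ in space $n \ge 1$, then $bw \sim wb$ in space
$O(n)$, for every basic letter $b$.
\end{Lem}

\begin{Proof}
Let $w = w_0,\ldots,w_m = \emptyset$ be the given sequence. Consecutive words
among the $w_p^{-1} b w_p$ are equivalent in space $O(n)$. Indeed, they differ
either by two elementary moves, or by the bounded move exchanging $b$ and
$b'^{-1} b b'$, for a basic letter $b'$. Hence $w^{-1} b w \sim b$, and
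$bw \sim ww^{-1}bw \sim wb$.
\end{Proof}

\begin{Lem} \label{1F}
Let $f: \{r,\ldots,s\} \to \BZ$ satisfy $|f(p+1) - f(p)| \le 1$, and assume that
it vanishes precisely at $r$ and $s$. Then $(r,s)$ is joined to a pair of the
form $(p,p)$ by a sequence of pairs $(p,q)$ with $f(p) = f(q)$, in which each
entry changes by at most $1$ at each step.
\end{Lem}

\begin{Proof}
We may suppose that $s \ge r+2$ and $f \ge 0$. Contracting the intervals on which
$f$ is constant, we may also suppose that $|f(p+1) - f(p)| = 1$ throughout.
Consider the graph whose vertices are the pairs $p \le q$ with $f(p) = f(q)$,
and whose edges change both entries by $\pm 1$. The vertex $(r,s)$ has degree
one. For any other vertex with $p < q$, we have $r < p \le q-2$ and $q < s$. Its
degree is the even number $u_p u_q + (2-u_p)(2-u_q)$, where $u_p$ counts the
neighbours of $p$ at which $f$ exceeds $f(p)$. The component of $(r,s)$ contains
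a second vertex of odd degree, which must be of the form $(p,p)$.
\end{Proof}

\begin{Proofof}{Theorem~\ref{1C}}
Let $w$ be a null word of length $n \ge 1$. Delete its basic letters one by one,
using Lemma~\ref{1D}. The result is null in $Q$, where it can be contracted in
space $\FL_Q(n)$. Each relator move $u \mapsto v$ of this contraction lifts to a
bounded move $u \mapsto vz$ in $E$, where $z$ consists of basic letters. We
delete these at once. Thus, $w \approx_d \emptyset$ in space $O(\FL_Q(n)+n)$.

It remains to prove the following, and to apply it $d$ times: if $w$ is null,
and $w \approx_i \emptyset$ in space $N$, then $w \approx_{i-1} \emptyset$ in
space $O(N)$.

Let $w = w_0,\ldots,w_m = \emptyset$ be the given sequence. The values
$\bar w_p$ lie in $\BZ^d$. Denote by $f(p)$ the $i$-th coordinate of $\bar w_p$.
Since $f(0) = f(m) = 0$, it suffices to show that $w_r \approx_{i-1} w_s$ in
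space $O(N)$, for consecutive zeroes $r < s$ of $f$.

Let $(p,q)$ and $(p',q')$ be consecutive pairs of the sequence from
Lemma~\ref{1F}. We have $w_{p'} \sim b w_p$ and $w_{q'} \sim b' w_q$, where each
of $b$ and $b'$ is either empty, or of the form $e_j^{\pm 1}$ with $j \le i$. By
Lemma~\ref{1E},
\[
w_{p'} w_{q'}^{-1} \sim b \, w_p w_q^{-1} \, b'^{-1}
\sim b b'^{-1} \, w_p w_q^{-1}
\]
in space $O(N)$. As $f(p) = f(q)$ and $f(p') = f(q')$, either $b = b'$, or
neither of them is $e_i^{\pm 1}$. In both cases,
$w_{p'} w_{q'}^{-1} \approx_{i-1} w_p w_q^{-1}$. Therefore,
$w_r w_s^{-1} \approx_{i-1} \emptyset$ in space $O(N)$. Multiplying from the
right by $w_s$, we get $w_r \sim w_r w_s^{-1} w_s \approx_{i-1} w_s$.
\end{Proofof}

\begin{Cor} \label{1G}
Let $R$ be a virtually polycyclic normal subgroup of a group $E$. If $E/R$ is
finitely presented and has linear filling length, then the same is true for $E$.
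\end{Cor}

\begin{Proof}
The group $R$ has a finite series of characteristic subgroups, whose successive
quotients are finite, or free Abelian of finite rank.
\end{Proof}

\section{Registers}
\label{2}

The finite presentation of $\Gamma$ remains fixed. We introduce a property of
subgroups of $\Gamma$, which is suitable for induction, and which for $\Gamma$
itself implies linear filling length. Its permanence properties all derive from
Proposition~\ref{2C}.

\begin{Def} \label{2A}
Let $\Lambda$ be a subgroup of $\Gamma$. \\[0.1cm]
(a)~$\Lambda$ is \emph{linearly connected} if there is a finite subset $\Sigma$
of $\Lambda$ with the following property. Every $g \in \Lambda$ admits a
\emph{path} $1 = g_0, g_1, \ldots, g_m = g$ such that
$g_j^{-1} g_{j+1} \in \Sigma$ and $\ell(g_j) = O(\ell(g))$ for all $j$. No bound
on $m$ is imposed. \\[0.1cm]
(b)~A \emph{register} on $\Lambda$ assigns to each $g \in \Lambda$ a word
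$\sigma(g)$ of value $g$ in the generators of $\Gamma$, such that
\[
\sigma(g) \sigma(h) \sim \sigma(gh) \quad \text{in space} \quad
O \bigl( \ell(g) + \ell(h) \bigr) \; .
\]
(c)~$\Lambda$ is \emph{controlled} if it is linearly connected and admits a
register.
\end{Def}

\begin{Rem} \label{2B}
(a)~For a register $\sigma$, we have $|\sigma(g)| = O(\ell(g))$. Furthermore,
$\sigma(1) \sim \emptyset$ in bounded space, and hence
$\sigma(g)^{-1} \sim \sigma(g^{-1})$ in space $O(\ell(g))$. \\[0.1cm]
(b)~Registers restrict to subgroups. For a fixed word $x$, the rule
$\bar x g \bar x^{-1} \mapsto x \sigma(g) x^{-1}$ is a register on
$\bar x \Lambda \bar x^{-1}$. Finite subgroups are controlled. \\[0.1cm]
(c)~If $\Gamma$ admits a register, then it has linear filling length. Indeed,
for a null word $a_1 \cdots a_n$, consecutive words among the
$\sigma(\bar a_1 \cdots \bar a_j) a_{j+1} \cdots a_n$ are equivalent in space
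$O(n)$.
\end{Rem}

\begin{Prop} \label{2C}
Let $\sigma$ and $\sigma'$ be registers on a linearly connected subgroup. Then
$\sigma(g) \sim \sigma'(g)$ in space $O(\ell(g))$.
\end{Prop}

\begin{Proof}
Let $(g_j)$ be a path to $g$, and $s := g_j^{-1} g_{j+1}$. As $s$ belongs to a
finite set, we have
\[
\sigma(g_{j+1}) \sigma'(g_{j+1})^{-1} \sim
\sigma(g_j) \sigma(s) \sigma'(s)^{-1} \sigma'(g_j)^{-1} \sim
\sigma(g_j) \sigma'(g_j)^{-1}
\]
in space $O(\ell(g))$. Thus, $\sigma(g) \sigma'(g)^{-1} \sim \emptyset$ in space
$O(\ell(g))$.
\end{Proof}

\begin{Cor} \label{2D}
For $i = 1,2$, fix a subgroup $\Lambda_i$, a register $\sigma_i$ on it, and words
$x_i$ and $y_i$. Assume that
$\bar x_1 \Lambda_1 \bar x_1^{-1} \cap \bar x_2 \Lambda_2 \bar x_2^{-1}$ is
linearly connected. Whenever $\lambda_i \in \Lambda_i$ are such that the two
words $x_i \sigma_i(\lambda_i) y_i$ have the same value $g$, these words are
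equivalent in space $O(\ell(g))$.
\end{Cor}

\begin{Proof}
Fix one such pair $(\mu_1,\mu_2)$, with value $g_0$. For any other,
\[
x_i \sigma_i(\lambda_i) y_i \sim
\bigl( x_i \sigma_i(\lambda_i \mu_i^{-1}) x_i^{-1} \bigr)
\bigl( x_i \sigma_i(\mu_i) y_i \bigr) \; .
\]
The first factors are the words assigned to $g g_0^{-1}$ by two registers on the
intersection, so that Proposition~\ref{2C} applies. The second factors differ by
a bounded move.
\end{Proof}

\begin{Prop} \label{2E}
Let $\Lambda'$ be of finite index in $\Lambda$. Then $\Lambda'$ is controlled if
and only if $\Lambda$ is.
\end{Prop}

\begin{Proof}
Fix a set $T$ of representatives of $\Lambda' \backslash \Lambda$ containing
$1$, and write the elements of $\Lambda$ as $g = g't$, with $g' \in \Lambda'$
and $t \in T$. Suppose that $\Lambda$ is controlled. The map $g \mapsto g'$
transforms paths in $\Lambda$ into paths in $\Lambda'$, with steps in
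$\Lambda' \cap T \Sigma T^{-1}$. Hence $\Lambda'$ is controlled.

For the converse, we may therefore assume $\Lambda'$ to be normal. Clearly
$\Lambda$ is linearly connected. Given a register $\sigma'$ on $\Lambda'$, put
$\sigma(g't) := \sigma'(g') [t]$. By Corollary~\ref{2D}, we have
$[t] \sigma'(h) \sim \sigma'(tht^{-1}) [t]$ in space $O(\ell(h))$, for
$h \in \Lambda'$. Together with the bounded moves
$[t_1][t_2] \sim \sigma(t_1 t_2)$, this shows that $\sigma$ is a register.
\end{Proof}

\begin{Prop} \label{2F}
Let $\Delta$ and $\Lambda$ be controlled subgroups. Assume that $\Lambda$
normalizes $\Delta$, that $\Delta \cap \Lambda$ is trivial, and that
$\ell(\lambda) = O(\ell(\delta \lambda))$ for $\delta \in \Delta$ and
$\lambda \in \Lambda$. Then $\Delta \Lambda$ is controlled.
\end{Prop}

\begin{Proof}
We have $\ell(\delta \lambda) \asymp \ell(\delta) + \ell(\lambda)$. Concatenation
of paths thus shows that $\Delta \Lambda$ is linearly connected. Let $\sigma$ and
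$\tau$ be registers on $\Delta$ and $\Lambda$. In order for
$\delta \lambda \mapsto \sigma(\delta) \tau(\lambda)$ to be a register, it is
sufficient that
\[
\tau(\lambda) \sigma(\lambda^{-1} \delta \lambda) \tau(\lambda)^{-1}
\sim \sigma(\delta)
\quad \text{in space} \quad O \bigl( \ell(\delta) + \ell(\lambda) \bigr) \; .
\]
For $\lambda$ in the finite set $\Sigma$ attached to $\Lambda$, this is
Proposition~\ref{2C}. In general, let $(\lambda_j)$ be a path to $\lambda$, and
$\delta_j := \lambda_j^{-1} \delta \lambda_j$. With
$s := \lambda_j^{-1} \lambda_{j+1}$, we get
\begin{align*}
\tau(\lambda_{j+1}) \sigma(\delta_{j+1}) \tau(\lambda_{j+1})^{-1}
& \sim \tau(\lambda_j) \,
\tau(s) \sigma(s^{-1} \delta_j s) \tau(s)^{-1} \, \tau(\lambda_j)^{-1} \\
& \sim \tau(\lambda_j) \sigma(\delta_j) \tau(\lambda_j)^{-1}
\end{align*}
in space $O(\ell(\delta) + \ell(\lambda))$. These equivalences form the required
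chain.
\end{Proof}

\section{Gluing along spaces of non-positive curvature}
\label{3}

The two theorems of this section transport contractions from a CAT(0) space to
the group $\Gamma$. In the first, the action is proper, but need not be
cocompact. In the second, it is cocompact, but need not be proper. \\

Let $\Lambda \subset \Gamma$ act by isometries on a CAT(0) space $X$. Fix
$o \in X$, and define the \emph{depth} of $x \in X$ as
\[
D(x) := 1 + d(x,\Lambda o) \; .
\]
Open balls will be denoted by $B(x,r)$.

\begin{Thm} \label{3A}
Assume that $\ell(\gamma) \asymp 1 + d(o,\gamma o)$ on $\Lambda$. Suppose given a
$\Lambda$-equivariant map $\rho: X \to \Lambda$ with $\rho(o) = 1$, subgroups
$\Lambda_1,\ldots,\Lambda_k$ of $\Lambda$, a finite subset $F$ of $\Lambda$, and
$0 < \varepsilon \le 1/2$, such that
\begin{enumerate}
\item[(i)] $d(x,\rho(x)o) = O(D(x))$,
\item[(ii)] for every $x \in X$, there is an index $i$ such that
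\[
\rho \bigl( B(x,\varepsilon D(x)) \bigr) \subset \rho(x) \Lambda_i F \; ,
\]
\item[(iii)] the $\Lambda_i$ are controlled, and so are all the intersections
$f^{-1} \Lambda_i f \cap f'^{-1} \Lambda_j f'$, for $f,f' \in F$.
\end{enumerate}
Then $\Lambda$ is controlled.
\end{Thm}

\begin{Proof}
Fix registers $\sigma_i$ on the $\Lambda_i$. For each element of the form
$g = f^{-1} \lambda f'$, with $f,f' \in F$ and $\lambda$ in some $\Lambda_i$,
choose one such expression, and put
\[
\tau(g) := [f]^{-1} \sigma_i(\lambda) [f'] \; .
\]
By (iii) and finitely many applications of Corollary~\ref{2D}, any other
expression of $g$ gives a word equivalent to $\tau(g)$ in space $O(\ell(g))$.

Call a subset of $X$ \emph{small} if it is contained in one of the balls
$B(x,\varepsilon D(x))$. On a small set, the depth varies by a factor of at most
$3$. If $\{y,y'\}$ is small, then by (ii), the word
\[
\tau(y,y') := \tau \bigl( \rho(y)^{-1} \rho(y') \bigr)
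\]
is defined. By (i), its length is $O(D(y))$. If $\{y,y',y''\}$ is small, then by
(ii), the three words in the following formula can be computed using the same
register $\sigma_i$. Therefore,
\begin{equation} \label{tri}
\tau(y,y') \tau(y',y'') \sim \tau(y,y'') \quad \text{in space} \quad O(D(y)) \; .
\end{equation}

Let $c: [0,1] \to X$ be a path from $o$ to $\gamma o$, where $\gamma \in \Lambda$.
A subdivision $T = \{0 = t_0 < \ldots < t_m = 1\}$ is \emph{adapted} to $c$ if
all $c([t_j,t_{j+1}])$ are small. In that case, put $y_j := c(t_j)$, and
\[
W(c,T) := \tau(y_0,y_1) \cdots \tau(y_{m-1},y_m) \; , \quad
\cost(c,T) := \sum_{j=0}^m D(y_j) \; .
\]
The word $W(c,T)$ has value $\gamma$, and length $O(\cost(c,T))$. We make three
observations.

First, let $c$ be $n$-Lipschitz, where $n \ge 1$. Then the rule
\[
t_{j+1} := \min \bigl( 1 \, , \, t_j + \varepsilon D(y_j) / 2n \bigr)
\]
defines an adapted subdivision. The sum of the $D(y_j)$ with $j \le m-2$ is at
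most $2n/\varepsilon$, and each of the last two terms is at most $2n$. Thus, its
cost is at most $\kappa n$, with $\kappa := 4 + 2/\varepsilon$.

Second, if $T$ and $T'$ are adapted to $c$, then
\[
W(c,T) \sim W(c,T \cup T') \sim W(c,T')
\]
in space $O(\cost(c,T) + \cost(c,T'))$. Indeed, insert the missing points one at
a time, and use (\ref{tri}).

Third, let $T$ be adapted to $c$, and let $c'$ be a path with the same end
points. If $c'$ is uniformly close enough to $c$, then all the sets
$c([t_j,t_{j+1}]) \cup c'([t_j,t_{j+1}])$ are small. Hence $T$ is adapted to
$c'$, and $\cost(c',T) \le 3 \cost(c,T)$. Put $y_j' := c'(t_j)$. By two
applications of (\ref{tri}), consecutive words among the
\[
\tau(y_0',y_1') \cdots \tau(y_{j-1}',y_j') \; \tau(y_j',y_j) \;
\tau(y_j,y_{j+1}) \cdots \tau(y_{m-1},y_m)
\]
are equivalent. Therefore, $W(c,T) \sim W(c',T)$ in space $O(\cost(c,T))$.

It follows that there is a constant $C$ with the following property, for all
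$\gamma$ and $n$. For an $n$-Lipschitz path $c$ from $o$ to $\gamma o$, the
words $W(c,T)$ of cost at most $3 \kappa n$ exist and lie in a single class for
equivalence in space $Cn$, and this class is a locally constant function of $c$.
But the set of such paths is connected, since the metric of $X$ is convex. Hence
the class does not depend on $c$.

Now let $c_\gamma$ be the geodesic from $o$ to $\gamma o$, and
$n_\gamma := 1 + d(o,\gamma o)$. Choose $T_\gamma$ adapted to $c_\gamma$, of
cost at most $\kappa n_\gamma$, and put
$\sigma(\gamma) := W(c_\gamma,T_\gamma)$. All our constructions being
$\Lambda$-invariant, the product $\sigma(\gamma) \sigma(\gamma')$ is of the form
$W(c,T)$, where $c$ is the concatenation of $c_\gamma$ and
$\gamma c_{\gamma'}$. Both $c$ and $c_{\gamma \gamma'}$ are $n$-Lipschitz, for
$n := 2(n_\gamma + n_{\gamma'})$, and both subdivisions have cost at most
$\kappa n$. Therefore, $\sigma$ is a register.

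Finally, the word $\sigma(\gamma)$ expresses $\gamma$ as a product of elements
$g_j = f^{-1} \lambda f'$ with $\sum \ell(g_j) = O(\ell(\gamma))$. Replacing each
$\lambda$ by a path in the corresponding $\Lambda_i$, we see that $\Lambda$ is
linearly connected.
\end{Proof}

\begin{Thm} \label{3B}
Let $\Gamma$ act by isometries on a CAT(0) space $Y$, and let $o \in Y$. Assume
that $Y$ lies within bounded distance of $\Gamma o$, that bounded subsets of
$\Gamma o$ are finite, and that the stabilizer $\Lambda$ of $o$ is controlled.
Then $\Gamma$ has linear filling length.
\end{Thm}

\begin{Proof}
Let $\sigma$ be a register on $\Lambda$. The orbits of $\Lambda$ in $\Gamma o$
are finite. Hence all $\Lambda \cap g \Lambda g^{-1}$ are of finite index in
$\Lambda$, and thus controlled (Proposition~\ref{2E}). Choose $R > 0$ such that
$Y$ lies within distance $R$ of $\Gamma o$, and such that the generators move
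$o$ by at most $R$. Let $\CT$ be a finite set of words containing the empty word
and the letters, and such that every point of $\Gamma o$ at distance at most
$4R$ from $o$ equals $\bar t o$, for some $t \in \CT$.

Consider products $x = t_1 \cdots t_n$ of $n$ words from $\CT$, with
$\bar x \in \Lambda$. The \emph{trace} of $x$ is the sequence of the points
$\bar t_1 \cdots \bar t_j o$, $0 \le j \le n$. Every sequence in $\Gamma o$ from
$o$ to $o$, with $n$ steps of size at most $4R$, is a trace. Put
$\hat x := x \sigma(\bar x)^{-1}$.

We claim that if the traces of $x$ and $x' = t_1' \cdots t_n'$ differ in at most
one place, then $\hat x \sim \hat x'$ in space $O(n)$. Merging two adjacent
factors in both products, we may suppose that the traces agree. The factors
still belong to a finite set. The elements
$\lambda_j := (\bar t_1' \cdots \bar t_j')^{-1} \bar t_1 \cdots \bar t_j$ then
lie in $\Lambda$, and $\ell(\lambda_j) = O(n)$. By Corollary~\ref{2D}, we have
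$\sigma(\lambda_{j-1}) t_j \sim t_j' \sigma(\lambda_j)$. The words
\[
t_1' \cdots t_j' \, \sigma(\lambda_j) \, t_{j+1} \cdots t_n
\]
thus form a chain in space $O(n)$. It shows that
$x \sim x' \sigma(\bar x'^{-1} \bar x)$, whence the claim.

Let $w$ be a null word of length $n$, with trace $(p_j)$. For $s \in [0,1]$, let
$p_j(s)$ be the point of the segment $[o,p_j]$ at distance $s \, d(o,p_j)$ from
$o$. By convexity, $d(p_j(s),p_{j+1}(s)) \le R$. Let $s$ decrease from $1$ to
$0$, in steps so small that each $p_j(s)$ moves by at most $R$. Replace each
$p_j(s)$ by a nearest point of $\Gamma o$, and move these points one at a time.
This joins the trace of $w$ to the constant trace, through traces differing in
one place. Hence $w \sim \hat w \sim \emptyset$ in space $O(n)$.
\end{Proof}

For finite $\Lambda$, we recover the well-known fact that groups acting properly
and cocompactly on proper CAT(0) spaces have linear filling length.

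\section{Reduction to root elements}
\label{4}

We first verify conditions (i) and (ii) of Theorem~\ref{3A} for arithmetic
groups. This is a quantitative form of the Siegel property, and classical in
substance (cmp.~\cite{Y} for $\SL_n$). The induction leading to
Theorem~\ref{4B} can then be carried out. For an arithmetic group $\Lambda$ and
an algebraic subgroup $P$ over $\BQ$, write $\Lambda_P := \Lambda \cap P(\BQ)$.

\begin{Prop} \label{4A}
Let $H$ be a connected reductive group over $\BQ$ without non-trivial
$\BQ$-characters, and $\Lambda \subset H(\BQ)$ a torsion-free arithmetic
subgroup. Let $X = H(\BR)/K_\infty$ be the quotient by a maximal compact
subgroup, with an invariant metric of non-positive curvature. Then there are
$o$, $\rho$, $\Lambda_i$, $F$ and $\varepsilon$ satisfying conditions (i) and
(ii) of Theorem~\ref{3A}, such that each $\Lambda_i$ is either trivial, or equal
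to $\Lambda_P$ for a proper parabolic $\BQ$-subgroup $P$ of $H$.
\end{Prop}

\begin{Proof}
Let $A$ be a maximal $\BQ$-split torus, $P_0$ a minimal parabolic
$\BQ$-subgroup containing it, and $\Delta$ the set of simple roots. By our
hypothesis on characters, $\Delta$ is a basis of the dual of $\Lie A(\BR)$.
According to \cite[Thm.~13.1]{B2}, there are $o \in X$, a finite subset $\Xi$ of
$H(\BQ)$, a compact subset $\omega$ of $P_0(\BR)$, and $0 < t \le 1$, such that
\[
X = \Lambda \, \Xi \, \omega \, A_t \, o \; , \quad \text{where} \quad
A_t := \{ a \in A(\BR)^0 \; , \; \alpha(a) \ge t \;\; \forall \, \alpha \in \Delta \} \; .
\]
We may assume that $K_\infty$ is the stabilizer of $o$, and that $\Xi$ and
$\omega$ contain $1$. As $\Lambda$ acts freely, we can fix expressions
$x = \gamma \xi b a o$ for all $x \in X$ in a $\Lambda$-equivariant way, the
expression of $o$ being the trivial one. Put $\rho(x) := \gamma$.

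For $\alpha \in \Delta$, let $P_\alpha \supset P_0$ be the maximal proper
parabolic $\BQ$-subgroup, the Lie algebra $\Fn_\alpha$ of whose unipotent radical
involves $\alpha$. Let $v$ be a rational generator of the top exterior power of
$\Fn_\alpha$, and $V$ the $H$-module generated by $v$ in the exterior algebra of
$\Lie H$. The stabilizer of the line through $v$ is $P_\alpha$. The weight
$\chi_\alpha$ of $v$ under $A$ has multiplicity one in $V$. All other weights
are of the form $\chi_\alpha - \sum_{\beta \in \Delta} n_\beta \beta$, with
$n_\beta \ge 0$ and $n_\alpha \ge 1$. The $\chi_\alpha$ are positive multiples of
the fundamental weights, and hence form another basis. Fix a
$K_\infty$-invariant norm on $V(\BR)$.

The vectors $w = \xi^{-1} \gamma \xi' v$, for $\xi,\xi' \in \Xi$ and
$\gamma \in \Lambda$, are non-zero, and lie in one lattice of $V(\BQ)$. Given
such a $w$, let $\mu$ be minimal among the weights for which the component
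$w_\mu$ is non-zero. The $\mu$-component of $b^{-1} w$, for $b \in \omega$, is
the image of $w_\mu$ under an element of a fixed compact subset of the
centralizer of $A$. Its norm is therefore bounded from below. Thus, there is
$c > 0$ such that for $a \in A_t$ and $b \in \omega$,
\[
\| a^{-1} b^{-1} w \| \ge c \, \chi_\alpha(a)^{-1} \; , \quad \text{and} \quad
\| a^{-1} b^{-1} w \| \ge c \, \alpha(a) \chi_\alpha(a)^{-1}
\;\; \text{if} \;\; w \notin \BQ v \; .
\]
Now let $x = \gamma \xi b a o$ and $y = \gamma' \xi' b' a' o$ be at distance $r$.
Put $q := (\gamma \xi)^{-1} \gamma' \xi'$ and $w := qv$. The element
$(ba)^{-1} q b' a'$ moves $o$ by $r$, so that its operator norm is $e^{O(r)}$.
Hence
\[
\| a^{-1} b^{-1} w \| \le e^{O(r)} \| a'^{-1} b'^{-1} v \|
\le e^{O(r+1)} \chi_\alpha(a')^{-1} \; .
\]
Compare this to the first lower bound, and exchange the roles of $x$ and $y$. We
get
\begin{equation} \label{r1}
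| \log \chi_\alpha(a) - \log \chi_\alpha(a') | = O(r+1) \; .
\end{equation}
The second lower bound then gives a constant $C$ such that
\begin{equation} \label{r2}
\log \alpha(a) \le C(r+1) \quad \text{unless} \quad q \in P_\alpha(\BQ) \; .
\end{equation}

Apply (\ref{r1}) to a point $y$ of $\Lambda o$ nearest to $x$. Then $a' = 1$, and
therefore $\| \log a \| = O(D(x))$. As $d(x,\gamma o) = O(1 + \| \log a \|)$,
this proves (i).

Conversely, $D(x) \le 1 + d(x,\gamma o) = O(1 + \| \log a \|)$. Since
$a \in A_t$, there are thus $\delta > 0$ and $D_0$ such that whenever
$D(x) \ge D_0$, some $\alpha \in \Delta$ satisfies
$\log \alpha(a) \ge \delta D(x)$. Choose $\varepsilon \le 1/2$ with
$2C \varepsilon \le \delta$, and enlarge $D_0$ so that $\delta D_0 > 2C$. If
$D(x) \ge D_0$, then (\ref{r2}) shows that for this $\alpha$, and all
$y \in B(x,\varepsilon D(x))$,
\[
\rho(x)^{-1} \rho(y) \in \Lambda \cap \xi P_\alpha(\BQ) \xi'^{-1} \; .
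\]
The right hand side is a single coset $\Lambda_P f$, where
$P := \xi P_\alpha \xi^{-1}$ depends only on $x$. Altogether, only finitely many
such cosets occur. If $D(x) < D_0$, then by (i), the elements
$\rho(x)^{-1} \rho(y)$ move $o$ by a bounded distance, and belong to a fixed
finite set. This proves (ii).
\end{Proof}

Let $G \subset \SL_m$ be a connected semi-simple group over $\BQ$, and
$\Lambda \subset G(\BQ)$ a torsion-free arithmetic subgroup. Assume $\Lambda$ to
be embedded in a finitely presented group $\Gamma$. By a \emph{root vector}, we
mean a non-zero rational element of a root space of $\Lie G$, with respect to
some maximal $\BQ$-split torus. Consider two hypotheses.
\begin{enumerate}
\item[$(\log)$] We have $\ell(\gamma) \asymp 1 + \log \| \gamma \|$ on $\Lambda$.
\item[(root)] For every root vector $Z$, the infinite cyclic group
$\Lambda \cap \exp(\BQ Z)$ admits a register.
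\end{enumerate}
Under $(\log)$, a unipotent element $u \ne 1$ of $\Lambda$ satisfies
$\ell(u^k) \asymp \log(2 + |k|)$. In particular, the group it generates is
linearly connected.

\begin{Thm} \label{4B}
Under hypotheses $(\log)$ and {\rm (root)}, the subgroup $\Lambda_H$ of $\Gamma$
is controlled, for every algebraic $\BQ$-subgroup $H$ of $G$. In particular,
$\Lambda$ is controlled.
\end{Thm}

\begin{Proof}
We shall use the following principle $(*)$: if $H = N \rtimes M$ over $\BQ$, and
if $\Lambda_N$ and $\Lambda_M$ are controlled, then so is $\Lambda_H$. Indeed,
the projection from $H$ to $M$ is polynomial. By $(\log)$, Proposition~\ref{2F}
therefore applies to $\Lambda_N \Lambda_M$, which is of finite index in
$\Lambda_H$ \cite[Sect.~7]{B2}.

Let $U$ be the unipotent radical of a minimal parabolic $\BQ$-subgroup. Choose a
basis of $\Lie U$ consisting of root vectors, ordered by decreasing height. Its
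initial segments span ideals. Hypothesis (root) and $(*)$ thus show that
$\Lambda_U$ is controlled. Every unipotent $\BQ$-subgroup is contained in some
such $U$. Restricting the register, we obtain the theorem for unipotent $H$ of
dimension one.

Now proceed by induction on $\dim H$. By Proposition~\ref{2E}, we may assume $H$
to be connected, and non-trivial. If $H$ is unipotent of dimension at least two,
or if it is neither unipotent nor reductive, then it is a semi-direct product of
groups of smaller dimension, and $(*)$ applies. If $H$ has a non-trivial
$\BQ$-character, then its kernel contains a subgroup of finite index of
$\Lambda_H$, and we conclude by induction.

In the remaining case, apply Proposition~\ref{4A} to $H$ and $\Lambda_H$. We have
$1 + d(o,\gamma o) \asymp 1 + \log \| \gamma \| \asymp \ell(\gamma)$. All the
groups in condition (iii) of Theorem~\ref{3A} are of the form $\Lambda_{H'}$,
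with $\dim H' < \dim H$. Hence that theorem applies.
\end{Proof}

\section{Registers for root elements}
\label{5}

It remains to establish hypothesis (root). This is where the rank intervenes. \\

Let $K$ be a number field, $\CO$ its ring of integers, and $S$ a finite set of
places containing the archimedean ones. Let $\CG \subset \SL_m$ be a simply
connected, absolutely almost simple and isotropic group over $K$. Assume that
\[
\sum_{v \in S} \operatorname{rank}_{K_v} \CG \ge 2 \; .
\]
The group $\Gamma := \CG(\CO_S)$ is finitely presented \cite{BS}. By
\cite[Thm.~A]{LMR}, it satisfies
$\ell(\gamma) \asymp 1 + \sum_{v \in S} \log \| \gamma \|_v$. Let $G$ be the
restriction of scalars of $\CG$ to $\BQ$, and $\Lambda$ a torsion-free subgroup
of finite index of $\CG(\CO)$. Then hypothesis $(\log)$ holds.

\begin{Thm} \label{5A}
In this situation, hypothesis {\rm (root)} holds, too.
\end{Thm}

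The archimedean case rests on the following two results.

\begin{Lem} \label{5B}
Assume that $G$ has real rank at least two. Let $P = N \rtimes L$ be a Levi
decomposition of a maximal proper parabolic $\BQ$-subgroup, and
$\Fn := \Lie N(\BR)$. Then the Lie algebra $\Fn$ has generators
$Z_1,\ldots,Z_r$, for which there are $\gamma_i \in \Lambda_L$ such that
$\Ad(\gamma_i)^k Z_i$ tends to zero exponentially as $k \to +\infty$.
\end{Lem}

\begin{Proof}
Put $V := \Fn / [\Fn,\Fn]$. Let $V' \subset V$ be spanned by the generalized
eigenspaces of the elements of $\Lambda_L$, for the eigenvalues of modulus less
than one. These eigenspaces lift to $\Fn$, which is nilpotent. It is therefore
sufficient to show that $W := V/V'$ is zero.

For $g \in L(\BQ)$ and $\gamma \in \Lambda_L$, a positive power of
$g \gamma g^{-1}$ lies in $\Lambda_L$. Hence $V'$ is stable under $L(\BQ)$, and
by Zariski density, under $L(\BR)$. Considering both $\gamma$ and $\gamma^{-1}$,
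we see that all eigenvalues of $\Lambda_L$ on $W$ have modulus one. In
particular, the traces of $\Lambda_L$ on $W$ are bounded.

Let $\chi$ be the determinant of the action of $L$ on $\Fn$, and $M$ the kernel
of $\chi^2$. The group of $\BQ$-characters of $L$ has rank one. By the theorem of
Borel and Harish-Chandra \cite[Sect.~13]{B2}, the group $\Lambda_L$ is thus a
lattice in $M(\BR)$. Let $\Fa$ be the Lie algebra of a maximal $\BR$-split torus
of $L$, and $\Fa_0 \subset \Fa$ the kernel of $\chi$.

We claim that $\Fa_0$ acts trivially on $W$. Otherwise, some
$a \in \exp(\Fa_0)$ has a largest eigenvalue $\mu > 1$ on $W$. Let $p$ be the
projector onto the corresponding eigenspace. Choose a compact neighbourhood
$\Omega$ of $1$ in $M(\BR)$, such that $\tr(p h' h) \ge 1/2$ for all
$h,h' \in \Omega$. By Poincar\'e recurrence, there are arbitrarily large $k$ for
which $\Lambda_L$ contains an element $h a^k h'$, with $h,h' \in \Omega$. Its
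trace equals $\mu^k \tr(p h' h) + o(\mu^k)$. This contradicts boundedness.

Choose simple roots of $\Fa$ in $\Lie G(\BR)$, for which $P$ is standard. As a
module over $\Lie L(\BR)$, the space $V$ is generated by the root spaces of the
simple roots occurring in $\Fn$. If $W \ne 0$, then one such root $\alpha$ is a
weight of $W$. By the claim, $\alpha$ is proportional to $\chi$, which is the sum
of the roots of $\Fn$, counted with multiplicities. These roots being positive,
they are all multiples of $\alpha$. In particular, no other simple root $\beta$
is adjacent to $\alpha$, since $\alpha + \beta$ would occur in $\Fn$. Thus, $\Fn$
is contained in a simple ideal of $\Lie G(\BR)$ of real rank one. But the ideal
generated by $\Fn$ is defined over $\BQ$, and $G$ is almost $\BQ$-simple. So $G$
has real rank one, contrary to our assumption.
\end{Proof}

\begin{Lem} \label{5C}
In the situation of Lemma~\ref{5B}, let $\Phi$ be the free group on symbols
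$\gamma_1,\ldots,\gamma_r$, acting on $N$ by conjugation, and
$E := \Lambda_N \rtimes \Phi$. Then for fixed $u \in \Lambda_N$, the word length
of $u^k$ in $E$ is $O(\log(2 + |k|))$.
\end{Lem}

\begin{Proof}
The group $E$ is a cocompact lattice in the compactly generated group
$N(\BR) \rtimes \Phi$. We may therefore measure lengths in the latter. The formula
\[
\exp(s Z_i) = \gamma_i^{-j} \exp \bigl( s \Ad(\gamma_i)^j Z_i \bigr) \gamma_i^j
\]
shows that $\exp(s Z_i)$ has length $O(\log(2 + |s|))$. So it suffices to write
$u^k$, for $k \ge 1$, as a product of a bounded number of elements
$\exp(s Z_i)$, with $|s| = O(k)$.

For this purpose, we may lift $u$ to the free nilpotent Lie group on the $Z_i$,
of the same class as $N$. That group is generated by the compact symmetric set
of the $\exp(s Z_i)$ with $|s| \le 1$. By Baire's theorem, a power of this set
contains a neighbourhood of $1$. If $C$ is large, then the dilation
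$Z_i \mapsto Z_i / Ck$ maps $u^k$ into that neighbourhood, for all $k \ge 1$. Now
apply the inverse dilation.
\end{Proof}

\begin{Proofof}{Theorem~\ref{5A}}
Let $Z$ be a root vector.

First, assume that $S$ consists of the archimedean places. Then $G$ has real rank
at least two, and $Z$ belongs to $\Lie N$, for some $P$ as in Lemma~\ref{5B}. Let
$u$ be a generator of $\Lambda \cap \exp(\BQ Z)$. By Corollary~\ref{1G}, the
group $E$ from Lemma~\ref{5C} has linear filling length. Hence shortest words
$w_k$ for the $u^k$ in $E$ satisfy $w_k w_l \sim w_{k+l}$ in $E$, in space
\[
O \bigl( \log(2 + |k|) + \log(2 + |l|) \bigr)
= O \bigl( \ell(u^k) + \ell(u^l) \bigr) \; .
\]
Replace each generator of $E$ by a fixed word for its image under the natural
homomorphism $E \to \Gamma$. Elementary moves become bounded moves, and the
$w_k$ become a register.

Next, assume that $S$ contains a finite place. A power of the corresponding prime
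ideal is principal. By Dirichlet's unit theorem, a power of its generator,
multiplied by a suitable unit, is an $S$-unit $\pi_0 \in \CO$, all of whose
archimedean absolute values exceed $1$. View $Z$ as a nilpotent element of the Lie
algebra of $\CG$ over $K$. By the Jacobson--Morozov theorem, there is a
co-character $\nu$ of $\CG$ over $K$ with $\Ad(\nu(s)) Z = s^2 Z$. A positive power
$\theta$ of $\nu(\pi_0)$ lies in $\Gamma$. After replacing $Z$ by an integral
multiple, we have
\[
e(v) := \exp(vZ) \in \Lambda \quad \text{and} \quad
\theta e(v) \theta^{-1} = e(\pi v) \; , \quad \forall \, v \in \CO \; ,
\]
where $\pi$ is a positive power of $\pi_0$. By Proposition~\ref{2E}, it suffices
to construct a register on $e(\CO)$.

Equip $K \otimes \BR$ with the maximum of the archimedean absolute values. Then
$\ell(e(v)) \asymp \log(2 + \|v\|)$. Fix a $\BZ$-basis of $\CO$, and a number $R$
bounding both the norms of its elements and the distance from any point of
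$K \otimes \BR$ to $\CO$. A \emph{carry sequence} for $v \in \CO$ is a sequence
$y_0 = v, y_1, \ldots$ in $\CO$, which vanishes from some index $n \ge 1$ on, and
satisfies $\| y_j - \pi^{-j} v \| \le 2R$ for all $j$. To it, we associate the
word
\[
[e(z_1)] [\theta] \, [e(z_2)] [\theta] \cdots [e(z_n)] [\theta] \; [\theta]^{-n} \; ,
\quad \text{where} \quad z_j := y_{j-1} - \pi y_j \; .
\]
The $z_j$ are bounded, and the value of the word is $e(v)$. Increasing $n$ amounts
to free expansions. Changing one $y_j$, with $0 < j < n$, is a bounded move on the
subword $[e(z_j)] [\theta] [e(z_{j+1})]$. Therefore, two carry sequences for $v$,
which both vanish from $n$ on, give words that are equivalent in space $O(n)$.

Define $\sigma(v)$ by choosing for $y_j$ a point of $\CO$ nearest to
$\pi^{-j} v$, and $n$ minimal. Then $n = O(\log(2 + \|v\|))$. If $\pm b$ belongs
to the basis, then $v+b, y_1, y_2, \ldots$ is a carry sequence for $v + b$. Hence
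$[e(b)] \sigma(v) \sim \sigma(v+b)$ in space $O(\log(2 + \|v\|))$. Given $v$ and
$v'$, join $0$ to $v$ by points $v_j$ of norm $O(\|v\|)$, with steps $b$ as above.
Consecutive words among the
\[
\sigma(v_j)^{-1} \sigma(v_j + v')
\]
are then equivalent in space $O(\ell(e(v)) + \ell(e(v')))$. In that space, we
thus have $\sigma(v)^{-1} \sigma(v+v') \sim \sigma(v')$. In other words,
$e(v) \mapsto \sigma(v)$ is a register.
\end{Proofof}

\begin{Cor} \label{5D}
The group $\Gamma = \CG(\CO_S)$ has linear filling length.
\end{Cor}

\begin{Proof}
By Theorems~\ref{4B} and \ref{5A}, the subgroup $\Lambda$ is controlled. If $S$
contains no finite place, then $\Lambda$ is of finite index, and we conclude by
Proposition~\ref{2E} and Remark~\ref{2B}~(c). Otherwise, let $Y$ be the product of
the Bruhat--Tits buildings of $\CG$ at the finite places of $S$, and $o$ a vertex.
The space $Y$ is CAT(0) and locally finite. The action of $\Gamma$ is cocompact,
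by the finiteness of class numbers \cite[Thm.~5.1]{B1}. The stabilizer of $o$ is
commensurable with $\Lambda$, hence controlled. Apply Theorem~\ref{3B}.
\end{Proof}

\section{The filling length of lattices}
\label{6}

Structure theory now reduces the main result (Theorem~\ref{6B}) to
Corollaries~\ref{1G} and \ref{5D}, and to the case of rank one. The latter is
known, but we include a short argument.

\begin{Prop} \label{6A}
A non-uniform lattice $\Gamma$ in a connected simple Lie group of real rank one
with trivial center has linear filling length.
\end{Prop}

\begin{Proof}
We may assume $\Gamma$ to be torsion-free. It is hyperbolic relative to finitely
many finitely generated, virtually nilpotent subgroups $P_i$ \cite{F}. Thus
\cite{O}, it has a finite presentation relative to the $P_i$, whose relative Dehn
function is linear. Complete it to an ordinary finite presentation, using finite
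presentations of the $P_i$ whose generators include all the elements of $P_i$
occurring in the relative relators.

A null word of length $n$ bounds a van Kampen diagram with $O(n)$ faces labelled
by relative relators, each of whose other faces is labelled by a null word in one
of the $P_i$. In a minimal such diagram, every interior edge lies on a face of the
first kind \cite[Lemma~2.15]{O}. Hence there are $O(n)$ edges, and all of them
are labelled by our generators. Collapse the diagram to its base point, face by
face and edge by edge. The boundary word never has more than twice as many
letters as there are edges. By Corollary~\ref{1G}, the $P_i$ have linear filling
length, so that each face can be crossed in space $O(n)$.
\end{Proof}

\begin{Thm} \label{6B}
Let $\Gamma$ be \\[0.1cm]
(a)~a lattice in a connected Lie group, or \\[0.1cm]
(b)~an $S$-arithmetic subgroup of a reductive group over a number field, where
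$S$ is a finite set of places containing the archimedean ones. \\[0.1cm]
Then $\Gamma$ has linear filling length.
\end{Thm}

\begin{Proof}
Linear filling length passes to finite direct products: sort the letters using
the commutation relators, and then contract each factor.

\noindent (a): the largest solvable normal subgroup $R$ of $\Gamma$ is
polycyclic, and $\Gamma/R$ is either finite, or virtually a lattice in a connected
semi-simple Lie group with finite center and without compact factors (see
\cite[Prop.~3.3]{PPS}). By Corollary~\ref{1G}, we may thus assume that $\Gamma$ is
a lattice in such a group, and that the center is trivial. Then $\Gamma$ is
virtually a direct product of irreducible lattices \cite[Thm.~5.22]{Ra}. So we may
assume it to be irreducible. If it is uniform, apply Theorem~\ref{3B} to the
symmetric space. If it is non-uniform of rank one, apply Proposition~\ref{6A}. In
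the remaining case, Margulis' arithmeticity theorem \cite[Chap.~IX]{M} says that
up to a finite kernel, $\Gamma$ is commensurable with a group $\CG(\CO)$ as in
Section~\ref{5}. Apply Corollary~\ref{5D}.

\noindent (b): up to commensurability and finite kernels, $\Gamma$ is the direct
product of a finitely generated Abelian group and of groups $\CG(\CO_S)$, for
simply connected, absolutely almost simple groups $\CG$ over number fields
\cite[Chap.~5]{PR}. If $\CG$ is anisotropic, then $\CG(\CO_S)$ acts properly and
cocompactly on a product of symmetric spaces and buildings, and Theorem~\ref{3B}
applies. If $\CG$ is isotropic, then either Corollary~\ref{5D} applies, or $S$
consists of a single archimedean place, in which case we use (a).
\end{Proof}

\begin{Cor} \label{6C}
Let $\Gamma$ be as in Theorem~\ref{6B}. \\[0.1cm]
(a)~$\Gamma$ satisfies a linear isodiametric inequality. \\[0.1cm]
(b)~Let $M$ be a closed Riemannian manifold with fundamental group $\Gamma$.
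There is a constant $C$ such that every null-homotopic loop of length $l \ge 1$
in $M$ can be contracted, keeping its base point fixed, through loops of length
at most $Cl$.
\end{Cor}

\begin{Proof}
The filling length bounds the intrinsic diameter \cite{GR}, whence (a). For (b),
use \cite[Thm.~E]{BR}.
\end{Proof}

\begin{Rem}
(a)~The contractions constructed here take exponentially many steps. For
$\SL_3(\BZ)$, this cannot be avoided \cite{E}. In higher rank, our method gives no
information on the Dehn function beyond the exponential bound, and it makes no
use of the main results of \cite{Y}, \cite{LY} or \cite{K}. \\[0.1cm]
(b)~We do not treat global function fields. There, the isotropic absolutely
almost simple groups which give finitely presented $S$-arithmetic groups have
total rank at least three. For them, \cite[Cor.~C]{K} gives a quadratic Dehn
function, and hence linear filling length.
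\end{Rem}

\begin{thebibliography}{BEW}

\bibitem[BEW]{BEW}
M.~Bestvina, A.~Eskin, K.~Wortman,
{\it Filling boundaries of coarse manifolds in semisimple and solvable arithmetic
groups}, J.~Eur.\ Math.\ Soc.~{\bf 15} (2013).

\bibitem[B1]{B1}
A.~Borel,
{\it Some finiteness properties of adele groups over number fields},
Publ.\ Math.\ IH\'ES~{\bf 16} (1963).

\bibitem[B2]{B2}
A.~Borel,
{\it Introduction aux groupes arithm\'etiques}, Hermann (1969).

\bibitem[BS]{BS}
A.~Borel, J.-P.~Serre,
{\it Cohomologie d'immeubles et de groupes $S$-arithm\'etiques},
Topology~{\bf 15} (1976).

\bibitem[Br]{Br}
M.R.~Bridson,
{\it Combings of semidirect products and $3$-manifold groups},
Geom.\ Funct.\ Anal.~{\bf 3} (1993).

\bibitem[BR]{BR}
M.R.~Bridson, T.R.~Riley,
{\it Free and fragmenting filling length},
J.~Algebra~{\bf 307} (2007), arXiv:math/0512162.

\bibitem[E]{E}
D.B.A.~Epstein, J.W.~Cannon, D.F.~Holt, S.V.F.~Levy, M.S.~Paterson, W.P.~Thurston,
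{\it Word processing in groups}, Jones and Bartlett (1992).

\bibitem[F]{F}
B.~Farb,
{\it Relatively hyperbolic groups}, Geom.\ Funct.\ Anal.~{\bf 8} (1998).

\bibitem[Ge]{Ge}
S.M.~Gersten,
{\it Finiteness properties of asynchronously automatic groups},
in: Geometric group theory (Columbus, 1992), de Gruyter (1995), 121--133.

\bibitem[GR]{GR}
S.M.~Gersten, T.R.~Riley,
{\it Filling length in finitely presentable groups},
Geom.\ Dedicata~{\bf 92} (2002), arXiv:math/0008030.

\bibitem[GPY]{GPY}
J.E.~Goodman, J.~Pach, C.K.~Yap,
{\it Mountain climbing, ladder moving, and the ring-width of a polygon},
Amer.\ Math.\ Monthly~{\bf 96} (1989).

\bibitem[Gr]{Gr}
M.~Gromov,
{\it Asymptotic invariants of infinite groups},
London Math.\ Soc.\ Lecture Note Ser.~{\bf 182}, Cambridge Univ.\ Press (1993).

\bibitem[K]{K}
R.~K\"ohl,
{\it Filling functions of $S$-arithmetic groups over global fields: the
Bux--Wortman conjecture}, working paper (2026), arXiv:2612.48275.

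\bibitem[LP]{LP}
E.~Leuzinger, Ch.~Pittet,
{\it Isoperimetric inequalities for lattices in semisimple Lie groups of rank $2$},
Geom.\ Funct.\ Anal.~{\bf 6} (1996).

\bibitem[LY]{LY}
E.~Leuzinger, R.~Young,
{\it Filling functions of arithmetic groups}, Ann.\ of Math.~{\bf 193} (2021).

\bibitem[LMR]{LMR}
A.~Lubotzky, S.~Mozes, M.S.~Raghunathan,
{\it The word and Riemannian metrics on lattices of semisimple groups},
Publ.\ Math.\ IH\'ES~{\bf 91} (2000).

\bibitem[M]{M}
G.A.~Margulis,
{\it Discrete subgroups of semisimple Lie groups}, Springer (1991).

\bibitem[O]{O}
D.V.~Osin,
{\it Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and
algorithmic problems}, Mem.\ Amer.\ Math.\ Soc.~{\bf 179} (2006).

\bibitem[PPS]{PPS}
R.~Palit, M.B.~Prajapati, R.~Shah,
{\it Dynamics of actions of automorphisms of discrete groups $G$ on
${\rm Sub}_G$ and applications to lattices in Lie groups}, arXiv:2010.12958.

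\bibitem[Pa]{Pa}
P.~Papasoglu,
{\it On the asymptotic cone of groups satisfying a quadratic isoperimetric
inequality}, J.~Differential Geom.~{\bf 44} (1996).

\bibitem[PR]{PR}
V.~Platonov, A.~Rapinchuk,
{\it Algebraic groups and number theory}, Academic Press (1994).

\bibitem[Ra]{Ra}
M.S.~Raghunathan,
{\it Discrete subgroups of Lie groups}, Springer (1972).

\bibitem[Ri]{Ri}
T.R.~Riley,
{\it Higher connectedness of asymptotic cones}, Topology~{\bf 42} (2003).

\bibitem[Y]{Y}
R.~Young,
{\it The Dehn function of $\SL(n;\BZ)$}, Ann.\ of Math.~{\bf 177} (2013).

\end{thebibliography}

\end{document}
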